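\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\D{\partial}
\def\tits{\partial_{T}}
\def\geo{\partial_{\infty}}
\def\rank{\operatorname{rank}}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\<{\langle}
\def\>{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{Rank rigidity without isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a locally compact, geodesically complete CAT(0) space whose Tits boundary has dimension $n-1\geq 1$. Suppose that the Tits boundary of the parallel set of every line has the same dimension, as happens when every line lies in an $n$-flat. We prove that $X$ is a symmetric space, a Euclidean building or a product. We assume neither isometries nor uniform bounds on the geometry. This removes the periodic flat from one theorem of Stadler and the geometric group action from another. For $n=2$ it proves the Rank Rigidity Conjecture of Ballmann and Buyalo, and shows that the group in its statement is not needed.
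\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Ballmann \cite{Ba85} and Burns--Spatzier \cite{BS87} proved that a Hadamard manifold with a quotient of finite volume is a symmetric space or a product if each of its geodesics lies in a flat plane. Among singular spaces, Euclidean buildings provide further examples. Call a CAT(0) space \emph{rigid} if it is a Riemannian symmetric space of higher rank, a Euclidean building of higher rank, or a non-trivial direct product. The following conjecture is due to Ballmann and Buyalo \cite{BBu08}.

\begin{conj}[Rank Rigidity]
A locally compact, geodesically complete CAT(0) space $X$ is rigid if its Tits boundary $\tits X$ has diameter $\pi$ and some group of isometries has all of $\geo X$ as its limit set.
\end{conj}

As in \cite{St22}, we put $\rank(X)=\dim(\tits X)+1$. The results closest to ours are the following.
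\begin{itemize}
\item Stadler proved the conjecture for geometric actions on spaces of rank $2$ \cite[Theorem~B]{St22}, see also \cite{St22b}. Ricks had treated the case of a non-minimal action on the boundary \cite{Ri18}.
\item Stadler also proved that a space of rank $n\geq2$ is rigid if every line lies in an $n$-flat and some $n$-flat is periodic \cite[Theorem~A]{St22}, \cite{StI}. Variants for cocompact spaces appear in \cite{StII,St24}.
\item Cavallucci, Lytchak and Stadler recently settled the conjecture for all geometric actions \cite{CLSa}, see also \cite{CLSb}. Several classes of polyhedra were known before \cite{BB95,BB00,CS11}.
\end{itemize}
All of these results use isometries of $X$. We show that Stadler's two theorems hold without any. We also weaken the assumption on flats to one on the parallel sets $P(c)$ of lines $c$.

\begin{introthm}\label{thm_A}
Let $X$ be a locally compact, geodesically complete CAT(0) space of rank $n$, $2\leq n<\infty$. The following are equivalent.
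\begin{enumerate}
\item The parallel set of every line in $X$ has rank $n$.
\item Every line in $X$ lies in an $n$-flat.
\item $\tits X$ is a spherical building.
\item $X$ is a finite product, each factor of which is a space of rank $1$, an irreducible symmetric space of higher rank, or an irreducible Euclidean building of higher rank.
\end{enumerate}
In particular, each of these conditions implies that $X$ is rigid.
\end{introthm}

Here rank $1$ means that the Tits boundary is discrete, so $\R$ is allowed as a factor. For $n=2$, condition (1) says that every line bounds a flat half-plane. We obtain the conjecture in rank $2$, with the group left out.

\begin{introthm}\label{thm_B}
Let $X$ be a locally compact, geodesically complete CAT(0) space whose Tits boundary has dimension $1$ and diameter $\pi$. Then $X$ is a symmetric space, a Euclidean building, or a product of two spaces of rank $1$.
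\end{introthm}

The implication from (1) to (2) needs no assumption on the rank of $X$.

\begin{introthm}\label{thm_C}
Let $X$ be a locally compact, geodesically complete CAT(0) space and $k$ a positive integer. If the parallel set of every line has rank at least $k$, then every line lies in a $k$-flat. In particular, if $\tits X$ has diameter $\pi$, then every line lies in a $2$-flat.
\end{introthm}

Thus the two common definitions of higher rank, by half-planes and by planes, agree.

\subsection{Strategy and predecessors}

As in \cite{St22}, we look for a \emph{regular point} of $\tits X$, that is, a point with a neighborhood contained in a round $(n-1)$-sphere. Rigidity then comes from the following two theorems.

\begin{thm}[{Lytchak \cite[Main Theorem]{Ly05}}]\label{thm_lytchak}
Suppose that a geodesically complete CAT(1) space of finite dimension has a non-empty proper closed subset which contains all antipodes of its points. Then the space is a spherical building or a non-trivial spherical join.
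\end{thm}

\begin{thm}[{Leeb \cite[Main Theorem]{Le00}}]\label{thm_leeb}
A locally compact, geodesically complete CAT(0) space whose Tits boundary is a connected, thick, irreducible spherical building is a symmetric space or a Euclidean building.
\end{thm}

In \cite{St22}, periodicity of a flat $F$ does two things. It turns branch points of $\tits F$ into half-planes orthogonal to $F$. It also moves these half-planes back to a compact set, where only finitely many directions can occur. We replace these two steps in reverse order.

First we show that the hyperplanes of $F$ along which half-spaces branch off have finitely many directions. Each such half-space determines a reflection of $F$, and these reflections permute each other's mirrors. Infinitely many directions would then produce a lattice of translations, which does the work of periodicity. As a consequence, the lines lying in exactly one $n$-flat form an open set.

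This does not yet exclude branch points. Two flats might stay close on a region shaped like a parabola and diverge outside of it, with no half-plane to witness this. We rule this out by dimension theory. Near a line which lies in exactly one $n$-flat, flats depend continuously on lines. Branching can then be repeated with continuous parameters, and this produces compact subsets of $X$ of infinite dimension.

Several ingredients have predecessors. The passage from a regular point to a building follows \cite[Section~3]{St22} and \cite{BL06}. Lemma~\ref{lem_locfin} ends with Stadler's argument on intersecting parallel sets \cite[Section~5]{St22}. The space $X^q$ of Section~\ref{sec_move} and our reflections are versions of Leeb's strong asymptote classes and holonomy \cite{Le00}. Baire's theorem is used to flatten parallel sets in \cite[Section~4]{CLSb}, there for geometric actions; see also \cite{OR22}.

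\subsection{Open questions}

Theorem~\ref{thm_B} has no analogue in rank $3$. For instance, let $X$ be the Euclidean cone over the real projective plane of constant curvature $\frac14$. This is a locally compact, geodesically complete CAT(0) space of rank $3$ and Tits diameter $\pi$, and it is not rigid. Every line lies in the cone over a projective line, which is a $2$-flat, and there are no $3$-flats. So the example also shows that the rank in Theorem~\ref{thm_A} cannot be replaced by the maximal dimension of a flat. Polyhedral examples of rank $3$ are given in \cite{BB00}.

We do not prove the full conjecture. Theorem~\ref{thm_A} says nothing about spaces of infinite rank, or about spaces of rank at least $3$ in which some parallel set has smaller rank. By the example, a proof of the conjecture in that generality has to use the group.

\subsection{Organization}

Section~\ref{sec_pre} collects background. In Section~\ref{sec_move} we study how Busemann functions and lines change with their ideal points. Theorem~\ref{thm_C} is proved in Section~\ref{sec_flats}. Section~\ref{sec_lines} contains the reflection argument and Section~\ref{sec_points} the dimension argument. Theorems~\ref{thm_A} and~\ref{thm_B} follow in Section~\ref{sec_final}.

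\section{Preliminaries}\label{sec_pre}

We refer to \cite{Ba95,BH99,KL97} for standard facts. Spaces are complete, distances are written $|x,y|$, and $B_r(x)$, $\bar B_r(x)$ are open and closed balls.

\subsection{CAT(1) spaces}

Let $Z$ be a CAT(1) space of finite dimension $d$ in the sense of \cite{Kl99}. Points at distance at least $\pi$ are \emph{antipodes}. A \emph{top sphere} is a subset isometric to the unit sphere $S^d$. Every point has an antipode in every top sphere \cite[Lemma~2.1]{BL06}. Applied to the links, this shows that a geodesic of length less than $\pi$ which ends in a top sphere can be continued inside that sphere to a geodesic of length $\pi$.

\begin{lem}\label{lem_spheres}
Let $\si,\si'\subset Z$ be top spheres.
\begin{enumerate}
\item If $z\in\si'\setminus\si$, $\eps>0$ and $|z,\si|+\eps\leq\frac\pi2$, then there is $z'\in\si'$ with $|z,z'|=\eps$ and $|z',\si|=|z,\si|+\eps$. In particular, if $\si'\neq\si$, then some point of $\si'$ has distance at least $\frac\pi2$ from $\si$.
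\item Let $v\in\si$ and $\si\cap B_\theta(v)\subset\si'$, where $0<\theta<\pi$. If the antipodes $\xi\in\si$ and $\xi'\in\si'$ of $v$ satisfy $|\xi,\xi'|<\theta$, then $\xi=\xi'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p\in\si$ be nearest to $z$. Continue $pz$ inside $\si'$ by the length $\eps$ to a point $z'$. This geodesic makes an angle of at least $\frac\pi2$ with $\si$. By comparison, $p$ is also nearest to $z'$.

(2) If $\xi\neq\xi'$, continue $\xi'\xi$ inside $\si$ to an antipode $a$ of $\xi'$. Then $0<|a,v|=|\xi,\xi'|<\theta$, so $a\in\si'$. But the only antipode of $\xi'$ in $\si'$ is $v$.
\end{proof}

A point $\xi\in Z$ is \emph{regular} if some ball $B_s(\xi)$ lies in a top sphere. All points of this ball are then regular, and every top sphere which meets the ball contains it.

\begin{lem}\label{lem_recognition}
Suppose that $Z$ is covered by top spheres and has a regular point. Suppose also that every regular point lies in a top sphere with each of its antipodes. Then $Z$ is a spherical building.
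\end{lem}

\begin{proof}
We use induction on $d$; the case $d=0$ is clear. Let $d\geq1$ and let $O$ be the open set of regular points. Note that $Z$ is geodesically complete.

Let $\xi\in O$, let $\hat\xi$ be an antipode, and let $\si$ be a top sphere containing $\hat\xi$ and $B_s(\xi)$. Given $z$ with $0<|z,\hat\xi|<s$, continue $z\hat\xi$ inside $\si$ to an antipode $a$ of $z$. Then $a\in B_s(\xi)$, so some top sphere $\si'$ contains $a$ and $z$. It contains $B_s(\xi)$, and hence the geodesic from $a$ through $\hat\xi$ to $z$. By convexity $\si'=\si$, so $z\in\si$. Thus $O$ contains the antipodes of its points, and the same is true of $Z\setminus O$.

If $O=Z$, then top spheres which meet coincide, and the assumptions show that $Z$ is a sphere. Otherwise $Z$ is a building or a join $Z_1\circ Z_2$, by Theorem~\ref{thm_lytchak}. The top spheres of a join are the joins of top spheres, cf.\ \cite[Lemma~2.3.8]{KL97}. An interior point of a segment from $z_1\in Z_1$ to $z_2\in Z_2$ is regular exactly if $z_1$ and $z_2$ are. So both factors inherit the assumptions, and they are buildings by induction.
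\end{proof}

\subsection{CAT(0) spaces}

Let $X$ be a locally compact CAT(0) space. A \emph{line} is an isometric embedding of $\R$. Lines and parametrized flats converge if they converge locally uniformly. We write $\geo X$ for the ideal boundary with the cone topology and $|\xi,\eta|\in[0,\pi]$ for the Tits angle. Convergence, continuity and neighborhoods at infinity refer to the cone topology, whereas balls at infinity are Tits balls. Note that $\xi_j\to\xi$ and $|\xi_j,\eta_j|\to0$ imply $\eta_j\to\xi$.

A Busemann function $b_\xi$ is convex and $1$-Lipschitz. Along a ray from $x$ to $\eta$, it has initial slope $-\cos\angle_x(\xi,\eta)$ and asymptotic slope $-\cos|\xi,\eta|$.

The parallel set of a flat $E$ splits as $P(E)=E\times CS(E)$. The ideal points of the cross section $CS(E)$ are those at distance $\frac\pi2$ from all of $\geo E$. For a line $c$ from $\eta$ to $\zeta$, the set $P(c)$ is the minimum set of $b_\eta+b_\zeta$. If both functions vanish at $c(0)$, we identify $CS(c)$ with $\{b_\eta\leq0\}\cap\{b_\zeta\leq0\}$.

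If $E_j\to E$, then limits of points of $P(E_j)$ lie in $P(E)$. If $X$ has rank $n$ and $F$ is an $n$-flat, then $CS(F)$ has no ideal points and is therefore compact. Hence, if $F_j\to F$, any sequence of flats parallel to the $F_j$ subconverges to a flat parallel to $F$.

Suppose that $\tits X$ is discrete. Then any two ideal points $\xi\neq\eta$ are joined by a line. Moreover, geodesics whose endpoints converge to $\xi$ and $\eta$ subconverge to such a line \cite[Lemma~III.3.1]{Ba95}.

We also use the quadrilateral inequality \cite{BN08}
\begin{equation}\label{eq_quad}
|x,y|^2+|x',y'|^2-|x,y'|^2-|x',y|^2\leq 2\,|x,x'|\,|y,y'|.
\end{equation}

\subsection{Covering dimension}

Compact subsets of a locally compact, geodesically complete CAT(0) space have finite covering dimension \cite{LN19}. Put $I=[0,1]$. We call a continuous map on $I^m$ \emph{separating} if it sends each pair of opposite faces to disjoint sets.

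\begin{lem}\label{lem_dim}
Let $K$ be a compact metric space and $\Psi:I^m\to K$ continuous. Suppose that $g\circ\Psi$ has non-zero degree over some point, for some continuous $g:K\to\R^m$. Then $\dim K\geq m$. This applies in particular if $\Psi$ is separating.
\end{lem}

\begin{proof}
The point is a stable value of $g$, so the claim is \cite[Theorem~VI.1]{HW41}. If $\Psi$ is separating, let the components of $g$ be Urysohn functions for the images of opposite faces.
\end{proof}

\section{Moving the endpoints of a line}\label{sec_move}

In this section $X$ is any locally compact CAT(0) space.

\subsection{Derivatives of Busemann functions}

Let $E\subset X$ be a flat or a flat half-plane, identified with $\R^k$ or $\R\times[0,\infty)$. We identify unit vectors with points of $\geo E$. For $v\in E$ put
\[\beta_v(x)=\lim_{t\to\infty}\frac{|x,tv|^2-t^2\|v\|^2}{2t}.\]
This is $\|v\|$ times the Busemann function of the direction of $v$, normalized at the origin. It is convex in $x$. It is also convex in $v$, because $y\mapsto|x,y|^2-\|y\|^2$ is convex on $E$. By \eqref{eq_quad},
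\begin{equation}\label{eq_lip}
\beta_v-\beta_w\ \text{ is }\ \|v-w\|\text{-Lipschitz}.
\end{equation}
If $E$ is a flat and $\pi_E$ is the nearest point projection, then $\beta_v=-\<v,\pi_E(\cdot)\>$ on $P(E)$.

Let $H=\R\times[0,\infty)$ be a flat half-plane, and let $q$ and $e$ be the ideal points in the directions $(1,0)$ and $(0,1)$. We say that $H$ \emph{points to} $q$. Write $\beta_s=\beta_{(1,s)}$ and define
\[\varphi_H=\lim_{s\downarrow0}\frac{\beta_s-\beta_0}{s}.\]
By convexity and \eqref{eq_lip}, the limit exists locally uniformly and is $1$-Lipschitz. We note three properties.
\begin{itemize}
\item[(H1)] Up to an additive constant, $\varphi_H$ depends only on the germ of the arc $\tits H$ at $q$.
\item[(H2)] On the parallel set of the boundary line of $H$ we have $\beta_s=\beta_0+sb_e$, and so $\varphi_H=b_e$.
\item[(H3)] If $H$ and $H'$ are the two halves of a flat plane, then $\varphi_H+\varphi_{H'}\geq0$, with equality on the plane. This follows from convexity of $\beta_s$ in $s\in\R$.
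\end{itemize}

The function $\varphi_H$ is itself a Busemann function in another space. Let $\rho_x$ be the ray from $x$ to $q$. Let $X^q$ be an ultralimit of the pointed spaces $(X,\rho_o(j))$, $j\to\infty$, and let $\iota:X\to X^q$ send $x$ to the sequence $(\rho_x(j))$. Then $X^q$ is CAT(0). The map $\iota$ is $1$-Lipschitz, and it is isometric on $P(\ell)$ for every line $\ell$ ending at $q$.

\begin{lem}\label{lem_buse}
We have $\varphi_H=b\circ\iota$, where $b$ is the Busemann function of the ray $r\mapsto\iota H(0,r)$ in $X^q$.
\end{lem}

\begin{proof}
Along $\rho_x$, the slope of $\beta_s$ lies between $-\sqrt{1+s^2}$ and $-1$, and the slope of $\beta_0$ is $-1$. So $\varphi_H$ is constant along $\rho_x$. Hence $\varphi_H(x)\leq|\iota x,\iota H(0,r)|-r$ for all $r$, and $\varphi_H\leq b\circ\iota$.

For the converse we may assume $\beta_0(x)=0$, since shifting the origin along the boundary of $H$ changes neither side. Fix $s,r>0$ and put $t=r/s$ and $y=H(t,r)$. The point $y$ lies in the horoball $\{\beta_0\leq-t\}$, and the point of this horoball nearest to $x$ is $\rho_x(t)$. Thus
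\[|x,y|^2\geq t^2+|\rho_x(t),y|^2\geq t^2+|\iota x,\iota H(0,r)|^2.\]
The function $\tau\mapsto|x,H(\tau,s\tau)|^2-\tau^2(1+s^2)$ is convex with asymptotic slope $2\beta_s(x)$. Comparing its values at $0$ and $t$ gives
\[2r\,\frac{\beta_s(x)}{s}\geq|\iota x,\iota H(0,r)|^2-r^2-|x,H(0,0)|^2.\]
Divide by $2r$, let $r\to\infty$, and then let $s\to0$.
\end{proof}

In particular, $\varphi_H$ is convex on $P(\ell)$ for every line $\ell$ ending at $q$.

\begin{lem}\label{lem_approx}
Suppose that every ray in $X$ lies in a line. Let $H$ point to $q$ and let $\ell$ be a line ending at $q$. Then there are lines $\ell_j\to\ell$ ending at the points of $\geo H$ in directions $(1,s_j)$, where $s_j\downarrow0$, and $1$-Lipschitz functions $\varphi_j\to\varphi_H$ such that $\varphi_j$ is affine on $P(\ell_j)$.
\end{lem}

\begin{proof}
For all but countably many $s>0$, the derivative $\frac{d}{ds}\beta_s(x)$ exists for every $x$ in a countable dense set. By \eqref{eq_lip} it then exists for every $x$. Choose such values $s_j\downarrow0$ and let $\varphi_j$ be the derivative at $s_j$. By convexity, $\varphi_j\to\varphi_H$.

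Let $\ell_j$ extend the ray from $\ell(-j)$ to the ideal point in direction $(1,s_j)$. If the $s_j$ decrease fast enough, then $\ell_j\to\ell$. On $P(\ell_j)$ the function $\beta_{s_j}$ is affine. So the difference quotients from the right are convex there, and those from the left are concave.
\end{proof}

\begin{lem}\label{lem_generic}
For almost every direction in a flat $E$, the lines $\ell\subset E$ in that direction satisfy $P(\ell)=P(E)$.
\end{lem}

\begin{proof}
As above, at almost every $v$ all the functions $v\mapsto\beta_v(x)$ are differentiable. Let $\ell$ have such a direction $v$. By (H2), $b_w+b_{-w}$ is constant on $P(\ell)$ for every unit vector $w\perp v$. So every line of $E$ orthogonal to $\ell$ splits off $CS(\ell)$.
\end{proof}

\subsection{Lines with a prescribed endpoint}

The next lemma compensates a perturbation of one end of a line by moving the other end inside a flat.

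\begin{lem}\label{lem_perturb}
Let $c$ be a line from $\eta$ to $\zeta$ with $o=c(0)$, and suppose $P(c)=E\times Y$ for a flat $E\supset c$. Let $\zeta_j\to\zeta$, $o_j\to o$ and $\theta_j\downarrow0$. Normalize $b_\eta$ and $b_{\zeta_j}$ at $o_j$, and assume
\[b_\eta+b_{\zeta_j}\geq\theta_j\psi_j\]
for functions $\psi_j$ which converge locally uniformly to a continuous function $\psi$. Assume that $\psi|_{P(c)}$ comes from a function on $Y$ which is bounded below and for which $\{\psi\leq0\}$ is compact.

Then, for large $j$, some line from $\geo E\cap\bar B_{\theta_j}(\eta)$ to $\zeta_j$ meets $\bar B_R(o)$. Here $R$ depends only on $c$, $E$ and $\psi$.
\end{lem}

\begin{proof}
Take $o$ as the origin of $E$. Choose $\kappa>0$ with $\psi\geq1-\kappa$ on $P(c)$. Choose $R$ such that the compact set
\[K=\{x\in CS(c)\mid \|\pi_Ex\|\leq\kappa,\ \psi(x)\leq0\}\]
lies in $B_{R-1}(o)$. Let $D_j$ be the closed ball of radius $\theta_j$ in $\eta^\perp\subset E$.

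For $u\in D_j$ put $y=t(\eta+u)$. If $j$ and $t$ are large, then $b_{\zeta_j}(y)>0$. Let $p$ be the point of the ray $y\zeta_j$ where $b_{\zeta_j}$ vanishes, and let $x=x_{j,t}(u)$ be the point of $\bar B_{R-1}(o_j)$ nearest to $p$. It depends continuously on $u$. We have $|y,p|=b_{\zeta_j}(y)\leq|y,o_j|$, and therefore $|y,x|\leq|y,o_j|$ by convexity. So there is $t_j$ such that for all $t\geq t_j$ and $u\in D_j$,
\begin{equation}\label{eq_horo}
b_{\zeta_j}(x)\leq0\quad\text{and}\quad\beta_{\eta+u}(x)\leq\beta_{\eta+u}(o_j)+\theta_j^2.
\end{equation}
The function $f=(\beta_\eta-\beta_{\eta+u})/\theta_j$ is $1$-Lipschitz and equals $\<u/\theta_j,\pi_E(\cdot)\>$ on $P(c)$. The assumption and \eqref{eq_horo} give $\psi_j(x)\leq f(x)-f(o_j)+\theta_j$. Hence every accumulation point $(x_\infty,w)$ of the pairs $(x,u/\theta_j)$, for $j\to\infty$ and $t\geq t_j$, satisfies
\begin{equation}\label{eq_limit}
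x_\infty\in CS(c)\quad\text{and}\quad\psi(x_\infty)\leq\<w,\pi_Ex_\infty\>.
\end{equation}

Let $m(u)$ be the component of $\pi_Ex_{j,t}(u)$ in $\eta^\perp$. By \eqref{eq_limit} and the choice of $\kappa$, the vector field $m(u)+\kappa u/\theta_j$ points outwards along $\D D_j$ once $j$ is large. By Brouwer's theorem it has a zero.

For these zeros, every accumulation point has $\pi_Ex_\infty=-\kappa w$, so $x_\infty\in K$ by \eqref{eq_limit}. Thus, for large $j$ and all $t\geq t_j$, the point $x$ is interior to $\bar B_{R-1}(o_j)$. This means that $x=p$, so the ray $y\zeta_j$ meets $\bar B_R(o)$. Now let $t\to\infty$.
\end{proof}

\begin{cor}\label{cor_perturb}
Let $c$ be a line from $\eta$ to $\zeta$ in a flat $E$, and suppose $P(c)=E\times Y$ with $Y$ compact. Then there is $R$ with the following property. For every $\theta>0$, each point in some neighborhood of $\zeta$ is joined to $\geo E\cap\bar B_\theta(\eta)$ by a line which meets $\bar B_R(c(0))$.
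\end{cor}

\begin{proof}
Given $\zeta_j\to\zeta$, take $o_j=c(0)$. Let $\theta_j\downarrow0$ so slowly that $\psi_j=(b_{\zeta_j}-b_\zeta)/\theta_j$ tends to $\psi=0$, and apply the lemma.
\end{proof}

\section{From half-spaces to flats}\label{sec_flats}

In this section $X$ is locally compact and geodesically complete. For each $x$, the function $c\mapsto|x,P(c)|$ is lower semicontinuous on the space of lines. Call a line \emph{generic} if all these functions are continuous at it. It suffices to test a countable dense set of points $x$, so generic lines are dense by Baire's theorem.

\begin{lem}\label{lem_genericline}
If $c$ is generic, then $P(c)=E\times Y$, where $E\supset c$ is a flat and $Y$ contains no line. If $Y$ is unbounded, then there is $e\in\geo Y$ such that $b_e$ is affine on $Y$ and has negative slope along every ray.
\end{lem}

\begin{proof}
Let $e\in\geo CS(c)$. Apply Lemma~\ref{lem_approx} to $c$ and the half-plane spanned by $c$ and $e$. Since $c$ is generic, every segment in $P(c)$ is a limit of segments in the sets $P(\ell_j)$. So $b_e$ is affine on $P(c)$, by (H2).

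Comparing initial and asymptotic slopes gives $\angle_y(e,e')=|e,e'|$ for all $y\in CS(c)$ and $e,e'\in\geo CS(c)$. In particular, every line in $CS(c)$ has a parallel through every point. Splitting off as many lines as possible gives the decomposition.

The rays in $Y$ from a fixed point form a convex set isometric to the Euclidean cone over $\tits Y$. On it, the symmetric function $\<te,t'e'\>=tt'\cos|e,e'|$ is affine in each variable. So this set is isometric to a closed convex cone in a Euclidean space, and it contains no line. The convex hull of its unit vectors is compact and misses the origin. Let $e$ be the direction of the shortest vector in this hull. Then $|e,e'|<\frac\pi2$ for all $e'\in\geo Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_C}]
Choose a generic line $c$, from $\eta$ to $\zeta$, for which $d=\dim E$ is minimal. By density, every line lies in a $d$-flat. Suppose $d<k$. Then each generic line has $\dim E>d$ or an unbounded factor $Y$. So each generic line, and hence every line, lies in the boundary of a flat half-space of dimension $d+1$.

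For our line $c$, the factor $Y$ is unbounded. Take $e$ from Lemma~\ref{lem_genericline}, and let $H$ be the half-plane spanned by $c$ and $e$, pointing to $\eta$. Lemma~\ref{lem_approx} gives lines $c_j\to c$ from the points $\eta_j\in\geo H$ in directions $(1,s_j)$ to points $\zeta_j$. With Busemann functions normalized at $o_j=c_j(0)$,
\[b_\eta+b_{\zeta_j}\geq b_\eta-b_{\eta_j}=:s_j\psi_j,\qquad\psi_j\to\psi=-\varphi_H.\]
On $Y$ we have $\psi=-b_e$. The convex set $\{\psi\leq0\}\subset Y$ contains no ray, so it is compact. Lemma~\ref{lem_perturb} yields lines $\la_j$ from points $v_j\in\geo E\cap\bar B_{s_j}(\eta)$ to $\zeta_j$, all meeting a fixed ball.

Let $H_j$ be a flat half-space of dimension $d+1$ with $\la_j\subset\D H_j$. The function $b_{v_j}+b_{\zeta_j}$ is minimal on $H_j$ and vanishes at $o_j$. Therefore
\[\psi_j\leq(b_\eta-b_{v_j})/s_j\quad\text{on }H_j.\]
The right hand side is $1$-Lipschitz. Passing to a limit, we find a half-space $H_\infty\subset E\times Y$ of dimension $d+1$ and a vector $w\in E$ with $\psi\leq\<w,\pi_E(\cdot)\>$ on $H_\infty$. The flat $\D H_\infty$ is parallel to $E$ because $Y$ contains no line. This forces $w=0$. So $H_\infty$ projects to an unbounded subset of $\{\psi\leq0\}\subset Y$, a contradiction.

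For the last claim, note that a line whose endpoints have Tits distance $\pi$ bounds a flat half-plane.
\end{proof}

\section{Regular lines}\label{sec_lines}

\subsection{Cross sections}

We will use induction on the rank. Cross sections need not be geodesically complete, so we work in a larger class.

\begin{dfn}
A locally compact CAT(0) space of rank $n\geq1$ is \emph{admissible} if its compact subsets have finite covering dimension, every ray lies in a line, and every line lies in an $n$-flat.
\end{dfn}

\begin{thm}\label{thm_main}
The Tits boundary of an admissible space is a spherical building.
\end{thm}

This is clear for $n=1$. \emph{From now on $X$ is admissible of rank $n\geq2$, and we assume Theorem~\ref{thm_main} in rank $n-1$.}

\begin{lem}\label{lem_cs}
Let $\ell$ be a line ending at $q$.
\begin{enumerate}
\item If $H$ points to $q$, then $\varphi_H$ is affine on some $n$-flat containing $\ell$.
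\item $CS(\ell)$ is admissible of rank $n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a limit of $n$-flats through the lines $\ell_j$ of Lemma~\ref{lem_approx}.

(2) The rank is $n-1$ because $\ell$ lies in an $n$-flat. Consider a ray from $y$ to $e$ in $CS(\ell)$. By (1) and (H2), applied to the parallel of $\ell$ through $y$, the function $b_e$ is affine on an $(n-1)$-flat through $y$ in $CS(\ell)$. The boundary of this flat contains an antipode of $e$. So $b_e$ has slope $-1$ in some direction of the flat, and the flat contains the ray. Exhausting a line by rays, we see that lines also lie in $(n-1)$-flats.
\end{proof}

Call a line \emph{regular} if it lies in only one $n$-flat, and \emph{singular} otherwise. The proof above shows that a line $\ell$ in an $n$-flat $F$ is regular exactly if $\geo P(\ell)=\geo F$, or equivalently $P(\ell)=P(F)$. In that case we call its endpoints \emph{regular directions} of $F$. Parallels of regular lines are regular, and Corollary~\ref{cor_perturb} applies to them.

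For an affine hyperplane $h$ in an $n$-flat $F$, the space $CS(h)$ has discrete Tits boundary. We call $h$ a \emph{wall} if this boundary has more than two points. This depends only on the parallel class of $h$, which we call its \emph{direction}.

\begin{lem}\label{lem_walls}
A line $\ell\subset F$ is singular if and only if it lies in a wall of $F$.
\end{lem}

\begin{proof}
Lines in walls are clearly singular. Conversely, let $\ell$ be singular and write $F=\ell\times F'$. By induction, $\tits CS(\ell)$ is a building, and $\tits F'$ is an apartment different from the whole building. So some hemisphere meets $\tits F'$ exactly in its boundary sphere. This sphere and $\ell$ span a hyperplane $h\subset F$. The center of the hemisphere is a third ideal point of $CS(h)$.
\end{proof}

\subsection{Walls have finitely many directions}

Let $h$ be a wall of $F$. Write $P(h)=h\times Y$ and $F=h\times\ga$, where $\ga(0)$ corresponds to $h$. Let $b_\pm$ be the Busemann functions of $e^\pm=\ga(\pm\infty)$, normalized at $\ga(0)$. We call $h$ a \emph{mirror} of $F$ if there is a third point $e\in\geo Y$ with
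\begin{equation}\label{eq_mirror}
\min_Y\,(b_e+b_+)=\min_Y\,(b_e+b_-).
\end{equation}
Every wall is parallel to a mirror, as one sees by shifting the parameter of $\ga$.

\begin{lem}\label{lem_locfin}
The mirrors of $F$ which meet a given compact set have only finitely many directions.
\end{lem}

\begin{proof}
Let $R$ be larger than the diameter of $CS(F)$. We first show, for a mirror $h$ as above, that some $y\in Y$ satisfies
\begin{equation}\label{eq_visible}
|y,\ga(0)|\leq3R\quad\text{and}\quad|y,\ga|\geq R.
\end{equation}
By \eqref{eq_mirror}, $b_-\geq b_+$ on a line from $e^+$ to $e$, and $b_+\geq b_-$ on a line from $e^-$ to $e$. These lines are asymptotic, and both functions tend to infinity towards $e$. So there is $x$ with $b_+(x)=b_-(x)>R$.

Let $y$ be the point of $C=\{b_+\leq R\}\cap\{b_-\leq R\}$ nearest to $x$. If $b_-(y)<R$, then $y$ is also the nearest point in $\{b_+\leq R\}$. Then $|x,y|=b_+(x)-R$, which gives $b_-(y)\geq R$ after all. So $b_-(y)=R$, and likewise $b_+(y)=R$. Hence $|y,\ga|\geq R$.

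If $|y,\ga(0)|>3R$, replace $y$ by the point of the segment $\ga(0)y$ at distance $3R$ from $\ga(0)$. This point lies in $C$. If its distance from $\ga(t)$ is $a$, then $|t|\leq R+a$, so $3R\leq R+2a$. This proves \eqref{eq_visible}.

Suppose the lemma fails. Then there are mirrors $h_j$ converging to a hyperplane $h\subset F$, none of them parallel to $h$. By \eqref{eq_visible}, we may assume that there are points $y_j\in P(h_j)$ converging to a point $y\in P(h)$ with $|y,F|\geq R$.

The flat through $y_j$ parallel to $h_j$ has bounded, and hence constant, distance from $P(h)$. So it projects to a parallel flat in $P(h)$. The projection of $y_j$ to $P(h)$ therefore lies in $P(h)\cap P(h_j)=P(F)$. These projections converge to $y$. Thus $y\in P(F)$, against the choice of $R$.
\end{proof}

Let $F=h\times\ga$ and $F'=h\times\ga'$ be $n$-flats in $P(h)$, where $h$ is an $(n-1)$-flat and $\ga,\ga'$ have a common ideal point $e$. There is a unique isometry $\tau:F\to F'$ which preserves the $h$-coordinate and $b_e$. We call it a \emph{transfer}. It has bounded displacement on a half-space. It also preserves the Busemann function of each point of the common hemisphere at infinity.

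\begin{lem}\label{lem_transfer}
A transfer sends every mirror of $F$ which is not parallel to $h$ to a mirror of $F'$.
\end{lem}

\begin{proof}
Let $m$ be such a mirror and $m'=\tau(m)$. Write
\[F=m\times\delta\subset P(m)=m\times Y,\qquad F'=m'\times\delta'\subset P(m')=m'\times Y',\]
with parametrizations that match under $\tau$. Let $b_\pm$ and $b'_\pm$ be the normalized Busemann functions of the ends of $\delta$ and $\delta'$. Let $f\in\geo Y$ be the third point which makes $m$ a mirror.

As $m$ is not parallel to $h$, we can choose $q\in\geo m\cap\geo m'$ in the interior of the common hemisphere. Let $\ell\subset m$ be a line ending at $q$ and $\ell'=\tau(\ell)$. By Lemma~\ref{lem_generic} we may arrange $P(\ell')=P(m')$.

Let $\varphi_\pm$ be the functions $\varphi_H$ of the two halves of the plane $\ell\times\delta$. Since $\tau$ preserves the Busemann functions of the points of $\geo F$ near $q$, they are also the functions of the halves of $\ell'\times\delta'$. So $\varphi_\pm$ restricts to $b_\pm$ on $Y$ and to $b'_\pm$ on $Y'$. Let $\varphi$ belong to the half-plane spanned by $\ell$ and $f$. Apply (H1) and (H3) to the product of $\ell$ with a line from $\delta(\pm\infty)$ to $f$. This gives
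\begin{equation}\label{eq_inf}
\min_X\,(\varphi+\varphi_\pm)=\min_Y\,(b_f+b_\pm).
\end{equation}

Rays in $F$ towards $q$ enter the half-space on which $\tau$ has bounded displacement. By Lemma~\ref{lem_buse}, $\varphi\circ\tau-\varphi$ is therefore bounded on $F$. So $\varphi$ is bounded on $m'$, and it has asymptotic slope $1$ along both ends of $\delta'$. Being convex on $P(m')$, it descends to a convex function on $Y'$.

By Lemma~\ref{lem_cs}(1) and the choice of $q$, each point $\delta'(j)$ lies on a line in $Y'$ along which $\varphi$ is affine. Let $f_j$ be an end of this line towards which $\varphi$ does not increase, and let $f'$ be an accumulation point of the $f_j$. Then $\varphi$ does not increase along rays to $f'$, so $f'\neq\delta'(\pm\infty)$. As $\tits Y'$ is discrete, the rays from $\delta'(j)$ to $f_j$ subconverge to a line from $\delta'(+\infty)$ to $f'$. On this line $\varphi$ is affine. So it has slope $-1$ towards $f'$.

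Let $\varphi'$ belong to the half-plane spanned by $\ell'$ and $f'$. The slope just found shows that $f$ and $f'$ define the same ideal point of $X^q$. By Lemma~\ref{lem_buse}, $\varphi-\varphi'$ is constant on $X$. Now \eqref{eq_inf} and its analogue for $Y'$ show that $\min_{Y'}(b_{f'}+b'_\pm)$ does not depend on the sign.
\end{proof}

\begin{cor}\label{cor_reflect}
If $h$ and $m$ are non-parallel mirrors of $F$, then the reflection of $F$ in $h$ sends $m$ to a mirror.
\end{cor}

\begin{proof}
With $e$ as in \eqref{eq_mirror}, let $F^\pm$ be the product of $h$ with a line from $e^\pm$ to $e$. Compose the three transfers $F\to F^+\to F^-\to F$. The composition preserves the $h$-coordinate, and by \eqref{eq_mirror} it sends $\ga(t)$ to $\ga(-t)$.
\end{proof}

\begin{prop}\label{prop_finite}
The walls of an $n$-flat have only finitely many directions. In particular, every $n$-flat contains regular lines.
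\end{prop}

\begin{proof}
By Lemma~\ref{lem_locfin} and Corollary~\ref{cor_reflect}, the mirrors through a point are finite in number, and their reflections generate a finite group.

Suppose there are infinitely many directions. Choose an infinite family $\mathcal M$ of pairwise non-parallel mirrors whose unit normals make angles less than $\frac\pi6$ with each other. Let $r_1,r_2$ be the reflections in two members $m_1,m_2$, and let $\Pi$ be the plane spanned by their normals. Then $\rho=r_1r_2$ is a rotation of $\Pi$ of order greater than $6$.

All normals of $\mathcal M$ lie in $\Pi$. Indeed, a mirror with normal outside $\Pi$ meets $m_1\cap m_2$, so the three reflections generate a finite subgroup of $O(3)$. Such a group preserves the axis of any of its rotations of order greater than $6$. The third normal would thus be orthogonal to $\Pi$, which our choice excludes.

Let $r_3$ be the reflection in a member of $\mathcal M$ which does not contain $m_1\cap m_2$. Then $a=\rho\,r_3\rho\,r_3$ is a non-trivial translation along $\Pi$. Together with $a'=\rho a\rho^{-1}$ it generates a lattice in $\Pi$. Each of $a^{\pm1}$ and $a'^{\pm1}$ is a fixed word in reflections. By Corollary~\ref{cor_reflect}, it sends mirrors to mirrors, except possibly for those in finitely many directions.

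Translations preserve directions, so this can be iterated. Hence all but finitely many members of $\mathcal M$ are parallel to mirrors which meet a fixed compact set. This contradicts Lemma~\ref{lem_locfin}. The last claim follows from Lemma~\ref{lem_walls}.
\end{proof}

\subsection{Regular lines form an open set}

\begin{lem}\label{lem_pass}
Let $\la_j$ and $\mu_j$ be lines ending at the same point $q_j$. Suppose that they converge to parallel regular lines $\la$ and $\mu$. If all $\mu_j$ are regular, then so are almost all $\la_j$.
\end{lem}

\begin{proof}
Otherwise we may assume that each $\la_j$ lies in two distinct $n$-flats. Both sequences of flats converge to the flat $F$ through $\la$. By Lemma~\ref{lem_spheres}(1) in $\tits CS(\la_j)$, the first flat contains a half-plane $H_j^1$, bounded by $\la_j$, whose orthogonal ray has Tits angle at least $\frac\pi2$ with every ray of the second flat orthogonal to $\la_j$. We may assume $H_j^1\to H\subset F$. Choose half-planes $H_j^2\to H$ in the second flats, also bounded by $\la_j$.

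The flats $G_j$ through $\mu_j$ converge to a flat $G$ parallel to $F$. By Lemma~\ref{lem_cs}(1), both functions $\varphi_{H_j^i}$ are affine on $G_j$. Any limit of these functions is $1$-Lipschitz, affine on $G$, and has slope $-1$ along $H(0,\cdot)$. So it has slope $-1$ along a parallel ray in $G$.

Thus there are rays in $G_j$ along which the slopes of both $\varphi_{H^i_j}$ tend to $-1$. By Lemma~\ref{lem_buse}, the Tits angle between the rays $\iota H_j^1(0,\cdot)$ and $\iota H_j^2(0,\cdot)$ in $X^{q_j}$ tends to $0$. But $\iota$ is isometric on $P(\la_j)$, so this angle is at least $\frac\pi2$.
\end{proof}

\begin{prop}\label{prop_open}
The set of regular lines is open.
\end{prop}

\begin{proof}
Suppose that singular lines $\la_j$ converge to a regular line $c\subset F$. By Corollary~\ref{cor_perturb}, after passing to a subsequence, there are lines $\mu_j$ from points $v_j\in\geo F$ to $\la_j(+\infty)$ which converge to a parallel of $c$.

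The lines in $F$ from $v_j$ through $c(0)$ converge to $c$. They are regular for large $j$, by Lemma~\ref{lem_walls} and Proposition~\ref{prop_finite}. Lemma~\ref{lem_pass}, with orientations reversed, shows that almost all $\mu_j$ are regular. A second application shows the same for the $\la_j$, a contradiction.
\end{proof}

\section{Regular points at infinity}\label{sec_points}

\subsection{Spheres through nearby points}

\begin{lem}\label{lem_family}
Let $\zeta_0$ be a regular direction of an $n$-flat $F$, and let $o\in F$. There are $R>0$, a neighborhood $V\subset\geo X$ of $\zeta_0$, and for each $\zeta\in V$ a top sphere $\si(\zeta)\ni\zeta$, with the following properties.
\begin{enumerate}
\item The antipode $v(\zeta)$ of $\zeta$ in $\si(\zeta)$ lies in $\geo F$. It is joined to $\zeta$ by a regular line which meets $\bar B_R(o)$ and whose flat has boundary $\si(\zeta)$. If $\zeta\in\geo F$, then $\si(\zeta)=\geo F$.
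\item If $\zeta_j\to\zeta$ in $V$, then $v(\zeta_j)\to v(\zeta)$, and any flats bounded by the $\si(\zeta_j)$ subconverge to a flat bounded by $\si(\zeta)$.
\item There is a continuous map $\Phi_F:V\times\geo F\to\geo X$ with $\Phi_F(\zeta,w)\in\si(\zeta)$, such that $\Phi_F(\zeta,w)=w$ whenever $\zeta\in\geo F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v_0\in\geo F$ be the antipode of $\zeta_0$. Take $R$ from Corollary~\ref{cor_perturb}, larger than the diameter of $CS(F)$. Let $\mathcal L$ be the compact set of lines $\la$ from $\geo F\cap\bar B_\theta(v_0)$ to $\bar V$ with $\la(0)\in\bar B_R(o)$. Choose first $\theta$ and then $V$ small. Then all lines in $\mathcal L$ are regular by Proposition~\ref{prop_open}, and their flats pass within distance $R$ of every point of $F\cap\bar B_{2R}(o)$. Moreover, every $\zeta\in V$ is the endpoint of a line in $\mathcal L$.

Suppose that two lines in $\mathcal L$, with flats $G$ and $G'$, end at $\zeta$ and start at points $v\neq v'$. The function $f=(\beta_v-\beta_{v'})/\|v-v'\|$ is $1$-Lipschitz, and it is linear of norm $1$ on $F$. So it takes a value $\geq R$ on $G$ and a value $\leq-R$ on $G'$. On the other hand, $\beta_v+b_\zeta$ is minimal on $G$ and $\beta_{v'}+b_\zeta$ is minimal on $G'$. This gives $f(p)\leq f(p')$ for all $p\in G$ and $p'\in G'$, a contradiction.

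So $\zeta$ determines the starting point $v(\zeta)$ and the boundary $\si(\zeta)$ of the flat. Statements (1) and (2) follow from this uniqueness and from compactness of $\mathcal L$.

For (3), view $\si(\zeta)$ as the unit sphere of a Euclidean space. Let $p_w\in F$ be the point at distance $1$ from $o$ towards $w$. The vector
\[\int_{\si(\zeta)}\bigl(b_u(o)-b_u(p_w)\bigr)\,u\;du\]
is a positive multiple of $w$ if $\si(\zeta)=\geo F$. By (2) it is non-zero for all $w$ once $V$ is small, and its direction $\Phi_F(\zeta,w)$ is continuous.
\end{proof}

By (2), the Tits distances among the points $\zeta$, $\Phi_F(\zeta,w)$ and $\Phi_F(\zeta,w')$ depend continuously on $(\zeta,w,w')$.

\subsection{Flats do not branch in regular directions}

Put $e_\theta=(\cos\theta,\sin\theta)$. Let $\Sigma[\alpha,\beta]\subset\R^2$ be the sector spanned by the $e_\theta$ with $\alpha\leq\theta\leq\beta$. For an isometric embedding $A:\R^2\to X$, let $A_\infty(\theta)$ be its ideal point in direction $e_\theta$.

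\begin{lem}\label{lem_nobranch}
Let $A,B:\R^2\to X$ be isometric embeddings which agree near the origin and satisfy $A_\infty(0)=B_\infty(0)$. Let $0<\theta_0<\frac\pi2$. Suppose that every line through $A(0)$ with endpoints within Tits distance $2\theta_0$ of $B_\infty(0)$ and $B_\infty(\pi)$ is regular. Then $A_\infty(\theta)=B_\infty(\theta)$ for $0\leq\theta\leq\theta_0$.
\end{lem}

\begin{proof}
\emph{Step 1: Splicing.} The maps $A$ and $B$ agree on $S=D+[0,\infty)e_0$, where $D$ is an open disc around the origin. By a \emph{plane} we mean an isometric embedding of $\R^2$ which agrees with them on $S$. The planes form a compact set.

Let $C,C'$ be planes and $0<\theta\leq\theta_0$. The open sets $S\pm[0,\infty)e_\theta$ intersect in $S$, and their union is a half-plane. Use $C$ on the first set and $C'$ on the second. This gives a local isometric embedding of the half-plane, and hence an isometric embedding.

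Suppose that the image $\la$ of $\R e_\theta$ is regular. The image of the half-plane lies in $P(\la)$, which is the product of $\R^n$ with a compact space. So the map extends to a plane $C*_\theta C'$. It is the only plane which agrees with $C$ on $\Sigma[0,\theta]$ and with $C'$ on $\Sigma[\theta-\pi,0]$. Put $C*_0C'=C'$. By uniqueness and compactness, $C*_\theta C'$ is continuous in $(C,C',\theta)$ wherever $\la$ is regular.

In every use below, one end of $\la$ is within $\theta_0$ of $B_\infty(0)$. The other is within $\theta_0$ of some $B_\infty(s-\pi)$ with $0\leq s\leq\theta_0$. So $\la$ is regular.

\smallskip
\emph{Step 2: A point which moves.} Suppose the conclusion fails. Then the path $B^s=A*_sB$, $0\leq s\leq\theta_0$, is not constant. Choose $p\in\R^2$ such that $B^s(p)$ is not constant. Let $[0,\alpha]$ be the maximal initial interval on which $B^s(p)$ is constant, so that $\alpha<\theta_0$.

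For $\alpha<\theta\leq\theta_0$, let $\mathcal P_\theta$ be the compact set of planes which agree with $A$ on $\Sigma[0,\alpha]$ and with $B$ on $\Sigma[\theta-\pi,0]$. We prove the following by induction on $m$.
\begin{quote}
For every $\theta\in(\alpha,\theta_0]$ there are a continuous family $C_t\in\mathcal P_\theta$, $t\in I^m$, and a continuous map $g:X\to\R^m$ such that $t\mapsto g(C_t(p))$ has non-zero degree over some point.
\end{quote}
All points $C_t(p)$ lie in one compact ball. So for large $m$ this contradicts Lemma~\ref{lem_dim}. The case $m=0$ is trivial.

\smallskip
\emph{Step 3: A deformation.} Given $\theta$, choose $\theta_1\in(\alpha,\theta]$ with $B^{\theta_1}(p)\neq B^\alpha(p)$. For $\theta_2\in(\alpha,\theta_1)$, $C\in\mathcal P_{\theta_2}$ and $s\in[\theta_2,\theta_1]$ put
\[C^s=C*_{\theta_2}B^s.\]
Then $C^s\in\mathcal P_\theta$ and $C^{\theta_2}=C$. As $\theta_2\downarrow\alpha$, uniqueness shows that $C\to B^\alpha$ and $C^{\theta_1}\to B^{\theta_1}$, uniformly in $C\in\mathcal P_{\theta_2}$. So we can fix $\theta_2$ such that no point $C^{\theta_1}(p)$ lies in the compact set
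\[W=\{C'(p)\mid C'\in\mathcal P_{\theta_2}\}.\]
We claim that
\begin{equation}\label{eq_stationary}
C^s(p)\in W\quad\text{implies}\quad C^s(p)=C(p).
\end{equation}

Indeed, let $x=C^s(p)=C'(p)$ with $C'\in\mathcal P_{\theta_2}$. The plane $C$ agrees with $C^s$ on $\Sigma[0,\theta_2]$ and with $C'$ on $\Sigma[\theta_2-\pi,0]$. Hence the Busemann functions of $C_\infty(\theta_2)$ and $C_\infty(\theta_2-\pi)$, normalized at $A(0)$, take the values $-\<e_{\theta_2},p\>$ and $\<e_{\theta_2},p\>$ at $x$. So $x$ lies in the parallel set of the regular line $C(\R e_{\theta_2})$.

In this parallel set, the rays from $x$ and from $C(p)$ to $C_\infty(0)$ are parallel. They also meet, because $p+re_0$ lies in one of the two sectors for large $r$. Thus $x=C(p)$.

\smallskip
\emph{Step 4: The degree.} Let $C_t\in\mathcal P_{\theta_2}$ and $g$ be given by the induction hypothesis, with non-zero degree over $y\in\R^m$. Put $g'=(g,|\cdot,W|)$ and consider the map $(t,s)\mapsto g'(C_t^s(p))$ on $I^m\times[\theta_2,\theta_1]$.

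The bottom face maps to $\R^m\times\{0\}$, with non-zero degree over $(y,0)$. By \eqref{eq_stationary} and the choice of $\theta_2$, the other faces avoid $\{y\}\times(-\infty,0]$. By compactness they avoid $\{y\}\times(-\infty,\delta]$ for some $\delta>0$. So the degree over $(y,\delta)$ is, up to sign, that of the bottom face. This completes the induction.
\end{proof}

\subsection{Small Tits balls have finite dimension in the cone topology}

\begin{lem}\label{lem_small}
Let $\zeta_0$ be a regular direction of an $n$-flat $F$. There are a neighborhood $V$ of $\zeta_0$ and numbers $\theta_0>0$ and $N$ with the following property. If a separating map $I^m\to V$ has an image of Tits diameter less than $\theta_0$, then $m\leq N$.
\end{lem}

\begin{proof}
We use the notation of Lemma~\ref{lem_family}. Fix a basis $w_1,\dots,w_n\in\geo F$. Shrink $V$ so that the points $\Phi_F(\zeta,w_i)$ are linearly independent in $\si(\zeta)$. By Proposition~\ref{prop_open} we can also arrange the following, for a small $\theta_0$: a line which meets $\bar B_{R+1}(o)$ is regular if its endpoints are within Tits distance $2\theta_0$ of $v(\zeta)$ and $\zeta$ for some $\zeta\in V$.

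Let $T(\zeta)\subset X^{n+1}\times\R^n$ be the set of tuples $(x_0,\dots,x_n,v(\zeta))$ of the following kind. The point $x_0\in\bar B_R(o)$ lies in a flat bounded by $\si(\zeta)$, and $x_i$ is at distance $1$ from $x_0$ towards $\Phi_F(\zeta,w_i)$. The sets $T(\zeta)$ are non-empty, compact and convex, and they depend upper semicontinuously on $\zeta$. They all lie in one compact convex set $K$. Put $N=\dim K<\infty$.

Suppose that $T(\zeta)$ meets $T(\zeta')$. Then $v(\zeta)=v(\zeta')=:v$, and two flats bounded by $\si(\zeta)$ and $\si(\zeta')$ share an $n$-simplex. Apply Lemma~\ref{lem_nobranch} to all corresponding $2$-planes in these flats which contain the ray from an interior point of the simplex to $v$. It follows that $\si(\zeta)\cap B_{\theta_0}(v)\subset\si(\zeta')$. By Lemma~\ref{lem_spheres}(2), either $\zeta=\zeta'$ or $|\zeta,\zeta'|\geq\theta_0$.

Now let $\Psi:I^m\to V$ be as in the statement. Then $T(\Psi(t))$ and $T(\Psi(t'))$ are disjoint whenever $t$ and $t'$ lie on opposite faces. Triangulate $I^m$, send each vertex $t$ into $T(\Psi(t))$, and extend over the simplices by geodesic coning. This gives a continuous map $I^m\to K$.

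If simplices shrink to a point $t$, then their images accumulate only in $T(\Psi(t))$, by semicontinuity and convexity. So the map is separating for a fine triangulation. Lemma~\ref{lem_dim} gives $m\leq N$.
\end{proof}

\subsection{Existence of regular points}

\begin{prop}\label{prop_regular}
$\tits X$ contains a regular point.
\end{prop}

\begin{proof}
\emph{Step 1: Moves.} An \emph{$(m,r)$-move at $\zeta\in\geo X$} is a continuous map $M:V\times I^m\to\geo X$, defined for a neighborhood $V$ of $\zeta$, such that $M(\zeta,\cdot)$ is separating and $|\xi,M(\xi,t)|\leq r$ for all $(\xi,t)$. After shrinking $V$, the images of $V\times J$ and $V\times J'$ are disjoint for each pair of opposite faces $J,J'$. We always assume this. In particular, $M$ is a move at all points near $\zeta$.

For an isometric embedding $A:\R^n\to X$, let $A_\infty(w)$ be the ideal point in the direction of a unit vector $w$. Fix a unit vector $w_0$. Let $\mathcal U$ be the set of those $A$ for which $A_\infty(w_0)$ is a regular direction. By Propositions~\ref{prop_finite} and~\ref{prop_open}, it is non-empty and open.

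For non-empty open $\mathcal V\subset\mathcal U$ and $r>0$, let $m(\mathcal V,r)$ be the supremum of all $m$ for which there is an $(m,r)$-move at $A_\infty(w_0)$ for some $A\in\mathcal V$. By Lemma~\ref{lem_small}, this number is finite for some pair. Choose $(\mathcal V,r)$ with the smallest value $m$. By minimality, for each $\delta\in(0,r]$, the $A\in\mathcal V$ with an $(m,\delta)$-move at $A_\infty(w_0)$ form an open dense subset of $\mathcal V$.

Choose $0<\eps\leq\min\{\frac r3,\frac\pi4\}$ and a non-empty open set $\mathcal V'$ such that $A\circ k\in\mathcal V$ whenever $A\in\mathcal V'$ and $k$ is a rotation by an angle of at most $\eps$. Let $w_1,\dots,w_l$ be an $\frac\eps8$-net in the set of unit vectors at angle $\eps$ from $w_0$. Intersecting finitely many open dense sets, we find $A\in\mathcal V'$ with $(m,\frac\eps8)$-moves
\[M_i:V_i\times I^m\to\geo X\quad\text{at }A_\infty(w_i),\qquad i=1,\dots,l.\]

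Put $F=A(\R^n)$ and $\zeta_0=A_\infty(w_0)$. Apply Lemma~\ref{lem_family} and write $\Phi_i(\zeta)=\Phi_F(\zeta,A_\infty(w_i))$. Choose the open neighborhood $V$ of $\zeta_0$ so small that for all $\zeta\in V$:
\begin{itemize}
\item $\Phi_i(\zeta)\in V_i$ and $|\zeta,\Phi_i(\zeta)|\leq2\eps$;
\item every point of $\si(\zeta)$ at distance $\eps$ from $\zeta$ is within $\frac\eps4$ of some $\Phi_i(\zeta)$.
\end{itemize}
Finally, choose $\theta\in(0,\frac\eps4]$ with $B_{2\theta}(\zeta_0)\subset V$.

\smallskip
\emph{Step 2: If $v\in\geo F\cap B_\theta(\zeta_0)$ is a regular direction of an $n$-flat $G$, then $\geo G\cap B_\theta(v)\subset\geo F$.}

Let $\zeta\in\geo G\cap B_\theta(v)$, and let $\zeta(s)$, $s\in I$, be the geodesic from $v$ to $\zeta$. It lies in $V$. Suppose that $|\Phi_i(v),\Phi_i(\zeta)|>\frac\eps4$ for some $i$. Let $\Phi_G$ be given by Lemma~\ref{lem_family} for $G$ and $v$. For $\xi$ near $v$ define
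\[M(\xi,t,s)=M_i\bigl(\Phi_i(\Phi_G(\xi,\zeta(s))),\,t\bigr).\]
This map moves $\xi$ by at most $2\theta+2\eps+\frac\eps8\leq r$.

For $\xi=v$ it equals $M_i(\Phi_i(\zeta(s)),t)$. Opposite faces in the $t$-directions have disjoint images, by our convention on $V_i$. The faces $s=0$ and $s=1$ map into the closed Tits balls of radius $\frac\eps8$ around $\Phi_i(v)$ and $\Phi_i(\zeta)$, and these are disjoint. So $M$ is an $(m+1,r)$-move at $v$. But $v=(A\circ k)_\infty(w_0)$ with $A\circ k\in\mathcal V$, which contradicts the definition of $m$.

Hence each $\Phi_i(\zeta)$ is within $\frac\eps4$ of $\Phi_i(v)\in\geo F$. So all points of $\si(\zeta)$ at distance $\eps$ from $\zeta$ are within $\frac\eps2$ of $\geo F$. Lemma~\ref{lem_spheres}(1) gives $\zeta\in\geo F$.

\smallskip
\emph{Step 3: The antipode $\xi_0\in\geo F$ of $\zeta_0$ is a regular point.}

Apply Lemma~\ref{lem_family} to $F$ and $\xi_0$. Every $\xi$ which is Tits close to $\xi_0$ is opposite, in some $n$-flat $G$, to a regular direction $v\in\geo F$ close to $\zeta_0$. By Step~2, $\geo G\cap B_\theta(v)\subset\geo F$. The antipode of $v$ in $\geo F$ is close to $\xi_0$, and so its distance from $\xi$ is less than $\theta$. By Lemma~\ref{lem_spheres}(2) it equals $\xi$. Thus $\xi\in\geo F$.
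\end{proof}

\section{The Tits boundary is a building}\label{sec_final}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The space $\tits X$ is covered by top spheres and has a regular point. By Lemma~\ref{lem_recognition}, it remains to find a top sphere through a regular point $\xi$ and an arbitrary antipode $\hat\xi$.

Choose a small ball $B_s(\xi)$ which lies in a top sphere, and a point $o\in X$. For any $x\in X$, the rays $o\xi$ and $x\xi$ lie in $n$-flats, and the boundaries of both flats contain $B_s(\xi)$. Let $\beta_v$ and $\beta'_v$ be the functions of these flats with origins $o$ and $x$, for $v$ in the cone over $B_s(\xi)$. Then $\beta_v(x)=-\beta'_v(o)$. Both $\beta_v(x)$ and $\beta'_v(o)$ are convex in $v$. So $\beta_v(x)$ is linear in $v$.

Taking asymptotic slopes along a ray to $\hat\xi$, we see that $v\mapsto-\cos|v,\hat\xi|$ is the restriction of a linear function to $B_s(\xi)$. It attains its maximum $1$ at $\xi$. Therefore $|v,\hat\xi|=\pi-|v,\xi|$ on $B_s(\xi)$. So every direction at $\xi$ starts a geodesic to $\hat\xi$. The union of these geodesics is the spherical suspension of the link of $\xi$ \cite[Lemma~4.1]{Ly05}, and hence a top sphere.
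\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
Theorem~\ref{thm_C} shows that (1) implies (2). If (2) holds, then $X$ is admissible, and Theorem~\ref{thm_main} gives (3).

Assume (3). The building $\tits X$ is a finite join of irreducible buildings, and $X$ splits accordingly \cite[Proposition~2.3.7]{KL97}. A factor with discrete boundary has rank $1$. The boundary of any other factor is connected, irreducible and not a sphere, so it carries a thick building structure \cite[Section~3.7]{KL97}. Theorem~\ref{thm_leeb} now gives (4).

Finally, assume (4). A line projects to a line or a point in each factor, and this projection lies in a flat whose dimension is the rank of the factor. So (2) holds, and (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
By Theorem~\ref{thm_C}, every line lies in a $2$-flat. Apply Theorem~\ref{thm_A} with $n=2$.
\end{proof}

\end{document}
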